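\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=2.7cm]{geometry}
\setlist[enumerate]{label=\normalfont(\roman*)}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\newtheorem{cons}[thm]{Construction}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
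\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}
\title[Minkowski Decompositions]{From Minkowski Decompositions to Fano Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fano manifolds, toric degenerations, mirror symmetry.}
\subjclass[2010]{14J45 (Primary), 14M25, 14J33 (Secondary)}

\begin{abstract}
We show that, in every dimension, compatible Minkowski decompositions of the faces of a reflexive polytope into empty polytopes determine a deformation of the toric variety to a terminal Fano variety. We give a necessary and sufficient combinatorial condition for this variety to be smooth. When it is smooth, or smoothable, we prove that the regularised quantum period is the period of the Laurent polynomial defined by the decompositions. The main tool is a local complete intersection Artin stack over the toric variety whose deformations are unobstructed. In dimension three we obtain a proof of mirror symmetry for Minkowski polynomials satisfying the matching condition of Corti--Hacking--Petracci, which does not use the classification of Fano threefolds.
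\end{abstract}
\maketitle

\section{Introduction}

We give a construction of Fano manifolds, together with their mirrors, from combinatorial data on a reflexive polytope of arbitrary dimension. In \cite{Prince} Prince obtains the Fano threefolds with very ample anti-canonical bundle by deforming Gorenstein toric varieties inside toric ambient spaces, one family at a time, and proposes to construct Fano fourfolds in the same way. Such a programme needs a general theorem which produces the deformation, decides whether it is a smoothing, and computes the quantum period of the result. We prove a theorem of this kind. It requires no ambient space.

Fix a reflexive polytope $P \subset N_\RR$ of dimension $n$, with toric variety $X_P$. A lattice polytope is \emph{empty} if its only lattice points are its vertices. A \emph{Minkowski datum} on $P$ consists of:
\begin{enumerate}
\item for each face $\sigma$, a decomposition $\sigma = \sum_{j \in J(\sigma)} F_{\sigma,j}$, up to translation, into empty polytopes of positive dimension;
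\item for each pair of faces $\tau \subset \sigma$, an injection $J(\tau) \to J(\sigma)$ which identifies the summands of $\tau$ with those faces of the $F_{\sigma,j}$ which are cut out by $\tau$ and have positive dimension.
\end{enumerate}
We require the injections to be compatible with composition. The datum determines a Laurent polynomial $f$ with Newton polytope $P$ and no constant term, whose restriction to $\sigma$ is a monomial multiple of $\prod_j \sum_{v} x^v$, where $v$ runs over the vertices of $F_{\sigma,j}$.

Call a subset $J \subset J(\sigma)$ \emph{unimodular} if the $F_{\sigma,j}$, $j \in J$, are simplices, and the edge vectors at one vertex of each together form part of a basis of $N$. Set
\[
\delta := \min\Big\{\, |J| + \dim \sum_{j \in J}F_{\sigma,j} \;:\; \sigma \text{ a face},\ J \subset J(\sigma) \text{ not unimodular} \Big\},
\]
with $\min \varnothing = \infty$. By a \emph{family} of deformations of $X_P$ we mean an irreducible subvariety, containing $[X_P]$, of the Hilbert scheme for a fixed high multiple of $-K_{X_P}$.

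\begin{thm}\label{thm:smoothing}
Every Minkowski datum gives rise to a family $H_0$ of deformations of $X_P$ whose general member $X$ is a Fano variety with Gorenstein terminal singularities. The variety $X$ is smooth if and only if $\delta > n$. Otherwise its singular locus has codimension exactly $\delta$.
\end{thm}

The \emph{regularised quantum period} of a Fano manifold $X$ and the \emph{period} of $f$ are
\[
\widehat{G}_X(t) = 1 + \sum_{d \geq 2} d!\,\big\langle \psi^{d-2}[\mathrm{pt}] \big\rangle_{0,1,d}\, t^d,
\qquad
\pi_f(t) = \sum_{d \geq 0} [f^d]_0\, t^d,
\]
where $d$ is the anti-canonical degree and $[\,\cdot\,]_0$ is the constant term. One says that $f$ is a \emph{mirror} of $X$ if these agree \cite{CCGGK}.

\begin{thm}\label{thm:mirror}
If $X$ is smooth then $\widehat{G}_X = \pi_f$. More generally, $\widehat{G}_{X'} = \pi_f$ for every smooth member $X'$ of a family containing $H_0$.
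\end{thm}

The \emph{Minkowski polynomials} of \cite{ACGK,CCGGK}, in three variables, also allow certain triangles which are not empty. Our method applies to these too; see \S\ref{sec:threefolds} for the definitions.

\begin{thm}\label{thm:threefolds}
Let $n=3$, and let $f$ be a Minkowski polynomial on $P$ which satisfies the matching condition. Then $X_P$ has a smoothing $X'$ with $\widehat{G}_{X'} = \pi_f$.
\end{thm}

The proofs consist of three steps.
\begin{enumerate}
\item We replace $X_P$ by an Artin stack $\cX \to X_P$. Locally $\cX$ is the quotient by a diagonalisable group of a complete intersection $\prod_v x_{1,v} = \cdots = \prod_v x_{r,v}$, with one variable for each vertex of each summand. A summand which degenerates to a point leaves no trace in this stack, and for this reason the charts glue.
\item We compute the tangent complex of $\cX$, and show by toric vanishing theorems that its obstruction space is zero. For a Minkowski datum, the total space of the resulting deformation of $X_P$ has explicit toric singularities.
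\item We count rational curves by specialising them to $\cX$, where they become unobstructed. The boundary divisors of $\cX$ correspond to the monomials of $f$, counted with multiplicity.
\end{enumerate}

The local deformations we use are due to Altmann \cite{Altmann}, and their presentation in Cox co-ordinates to Mavlyutov \cite{Mavlyutov}. Toric Artin stacks of the type used here appear in \cite{Satriano,GillamMolcho}. The closest earlier result is that of Corti--Hacking--Petracci \cite{CHP}, who prove the existence of the smoothing in Theorem~\ref{thm:threefolds} by deforming a Deligne--Mumford partial resolution of $X_P$. In their setting the equality of periods is obtained by locating the smoothing in the Mori--Mukai list and comparing with the tables in \cite{ACGK,CCGK}, and they point out that a conceptual explanation is missing. Theorem~\ref{thm:threefolds} supplies one. For a given degeneration to a toric variety with a small resolution, mirror theorems follow from disc counting \cite{NNU,GalkinMikhalkin,Tonkonog}. The interpretation of $\widehat{G}_X$ as a naive count of curves is due to Mandel \cite{Mandel}; we prove the version we need directly.

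Our results establish part of the correspondence between Laurent polynomials and Fano varieties conjectured in \cite{CKPT}, and not the whole of it. We treat only reflexive polytopes, and we do not claim that every smoothing of $X_P$ arises from our construction.

\subsection*{Conventions}
We work over $\CC$. The lattice $N$ has rank $n \geq 2$, $M$ is its dual, and $T := N \otimes \CC^\star$. A \emph{face} of $P$ is a non-empty proper face. The fan of $X_P$ consists of the cones over the faces $\sigma$, and we write $U_\sigma$, $O_\sigma$ and $V_\sigma$ for the corresponding chart, orbit and orbit closure. The polar polytope is $P^\circ = \{m : m \geq -1 \text{ on } P\}$. For $m \in \partial P^\circ \cap M$ we let $\tau(m)$ be the face on which $m = -1$. If $\sigma$ is a facet, $m_\sigma$ is the dual vertex.

\section{Minkowski complexes and toric stacks}\label{sec:stacks}

\subsection{Products and joins}
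Given a lattice polytope $K$, let $L^\star$ be the lattice of integral affine functions on $K$, and $L$ its dual. Let $B_K$ be the semigroup ring spanned by the $\chi^u$ with $u \in L^\star$ non-negative on $K$, and set $Y_K := \Spec B_K$. The monomial $z := \chi^1$ cuts out the toric boundary of $Y_K$. The join $K' * K''$ is the polytope whose cone is the direct sum of the cones over $K'$ and $K''$. We have
\[
B_{K' * K''} = B_{K'} \otimes B_{K''}, \quad z = z'z''; \qquad\qquad B_{K' \times K''} = (B_{K'} \otimes B_{K''})/(z'-z'').
\]
The second formula holds because a non-negative affine function on a product is a sum of non-negative functions on the factors, uniquely up to moving a constant.

\begin{dfn}
A \emph{PJ polytope} is a lattice polytope obtained from points by repeatedly taking products and joins.
\end{dfn}

Faces of PJ polytopes are PJ polytopes, and all PJ polytopes are empty. We record the construction of $K$ by a rooted tree, whose leaves are the points and whose other nodes are labelled $\times$ or $*$. We may assume that each labelled node has at least two children, that the children of a $\times$-node are $*$-nodes, and that no child of a $*$-node is a $*$-node.

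A vertex of $K$ is a subtree which contains the root, every child of each of its $\times$-nodes, and exactly one child of each of its $*$-nodes. For each node $\nu$ let $h_\nu \in L^\star$ be the function equal to $1$ on the vertices containing $\nu$ and $0$ on the others, and set $w_\nu := \chi^{h_\nu}$. By induction, $Y_K$ is the complete intersection, in the affine space with co-ordinates $w_\nu$, given by
\begin{equation}\label{eq:tree}
w_\nu = \prod_{\mu \text{ child of } \nu} w_\mu \quad (\nu \text{ a $*$-node}), \qquad\qquad w_\nu = w_\mu \quad (\mu \text{ a child of a $\times$-node } \nu).
\end{equation}
These are among the toric complete intersections classified by Nakajima \cite{Nakajima}.

Write $K = \prod_{j \in J(K)} K_j$, where the \emph{factors} $K_j$ have positive dimension and are not products. This decomposition is unique, and the factors are joins. Set
\[
W(K) := \CC^{J(K)}/\{\text{constant functions}\}.
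\]
An element $a \in W(K)$ defines the first order deformation
\begin{equation}\label{eq:first_order}
\{z_j = z + \varepsilon a_j \text{ for all } j\} \subset \AA^1_z \times \prod_j Y_{K_j}
\end{equation}
of $Y_K$. If $K'$ is a face of $K$, each factor of $K'$ comes from a unique factor of $K$. This gives a map $J(K') \to J(K)$, and so a pull-back $W(K) \to W(K')$. The chart of $Y_K$ corresponding to $K'$ is the product of $Y_{K'}$ with a torus. On this chart \eqref{eq:first_order} becomes the deformation given by the pull-back of $a$. Indeed, if the face of $K_j$ is a point then the $j$th equation only eliminates a variable, and if it has several factors then their boundary monomials all equal $z_j$.

\subsection{Minkowski complexes}

\begin{dfn}
A \emph{Minkowski complex} $K$ over $P$ consists of a PJ polytope $K_\sigma$ and an integral affine surjection $\pi \colon K_\sigma \to \sigma$ for each face $\sigma$, together with an isomorphism over $\tau$ of $K_\tau$ with the face $\pi^{-1}(\tau)$ of $K_\sigma$ for each $\tau \subset \sigma$. We require these isomorphisms to be compatible with composition, and $K_v$ to be a point for each vertex $v$ of $P$.
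\end{dfn}

The $K_\sigma$ glue to a polyhedral complex. Summing over its vertices $q$, we define
\[
f_K := \sum_q x^{\pi(q)}.
\]
This polynomial has Newton polytope $P$ and no constant term. We abbreviate $Y_{K_\sigma}$ and $W(K_\sigma)$ to $Y_\sigma$ and $W_\sigma$.

\begin{eg}\label{eg:datum}
Given a Minkowski datum, let $\Delta_{\sigma,j}$ be the standard simplex on the vertex set of $F_{\sigma,j}$. Set $K_\sigma := \prod_j \Delta_{\sigma,j}$, and let $\pi$ be the sum of the natural maps. This is a Minkowski complex, with $J(K_\sigma) = J(\sigma)$ and $f_K = f$.
\end{eg}

\begin{cons}
Let $T_\sigma$ be the dense torus of $Y_\sigma$. The map $\pi$ extends linearly to $L \to N$, and so gives a homomorphism $T_\sigma \to T$. Define
\[
\cU_\sigma := [(Y_\sigma \times T)/T_\sigma].
\]
The invariant functions are spanned by the $\chi^m$ for which $m \geq 0$ on $\sigma$, so $\cU_\sigma$ has good moduli space $U_\sigma$ in the sense of \cite{Alper}. For $\tau \subset \sigma$ the preimage of $U_\tau$ is given by the chart of $Y_\sigma$ for the face $\pi^{-1}(\tau)$, and is canonically $\cU_\tau$. Hence the $\cU_\sigma$ glue to an Artin stack $\cX$ with an action of $T$ and a good moduli space $p \colon \cX \to X_P$.
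\end{cons}

Letting $G_\sigma := \ker(T_\sigma \to T)$, we have $\cU_\sigma \cong [Y_\sigma/G_\sigma] \times O_\sigma$. In particular $\cX$ is a local complete intersection. Since each $K_v$ is a point, $p$ is an isomorphism over $X^{\circ} := \bigcup_v U_v$, whose complement has codimension at least two. Finally, each vertex $q$ of $K$ defines an open substack $U_q \subset \cX$. As $\pi(q) \in \partial P$ is primitive, $U_q$ is the smooth toric variety $\AA^1 \times (\CC^\star)^{n-1}$ of the ray through $\pi(q)$.

\section{Deformations of the stack}\label{sec:deformations}

Let $\cT^i$ denote the $i$th cohomology sheaf of $p_\star \LL_\cX^\vee$, where $\LL_\cX$ is the cotangent complex. Let $\sigma$ be a facet, with $B = B_{K_\sigma}$ and $G = G_\sigma$, and let $\mathfrak{g}$ be the Lie algebra of $G$. Since $G$ acts generically freely and $Y_\sigma$ is a complete intersection, $\cT^i = 0$ for $i \neq 0,1$, while
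\[
\cT^0(U_\sigma) = \Der(B)^G/(\mathfrak{g} \otimes B^G), \qquad \cT^1(U_\sigma) = (T^1_{Y_\sigma})^G.
\]
For any face $\sigma$ the module $\cT^1(U_\sigma)$ is $M$-graded, and its part of degree $m$ is the part of $T^1_{Y_\sigma}$ of degree $\pi^\star m$. Our sign convention is that \eqref{eq:first_order} has degree $-1 \in L^\star$.

\begin{lem}\label{lem:T1}
Let $K$ be a PJ polytope and $u \in L^\star$. The part of $T^1_{Y_K}$ of degree $u$ is zero unless $\min_K u = -1$. If this minimum is $-1$, and is attained along the face $K'$, restriction to the chart of $K'$ identifies this part with $\chi^{u+1} W(K')$.
\end{lem}
\begin{proof}
The module $T^1$ is the cokernel of the Jacobian matrix of \eqref{eq:tree}. Call a node $\nu$ \emph{active} if $u + h_\nu \geq 0$ on $K$. In degree $u$ the source of the Jacobian consists of the vector fields $\sum b_\nu \chi^u w_\nu \partial/\partial w_\nu$, where $\nu$ runs over the active nodes and $b_\nu \in \CC$. The target has one basis element $\chi^u w_\nu$ for each equation attached to an active node $\nu$. The components of the map are
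\[
b_\nu - \sum_{\mu \text{ active child of } \nu} b_\mu \quad (\nu \text{ a $*$-node}), \qquad\qquad b_\nu - b_\mu \quad (\mu \text{ a child of a $\times$-node } \nu).
\]
If $\min u \leq -2$ no node is active. If $\min u \geq 0$ every node is active, and the map is surjective, as we see by solving for the $b_\nu$ from the root downwards.

If $\min u = -1$, then $\nu$ is active exactly when every vertex of $K'$ contains $\nu$. The active nodes form a subtree which contains the root, every child of an active $\times$-node, and at most one child of an active $*$-node. Call an active $*$-node \emph{final} if it has no active child. The face $K'$ is a product of non-trivial joins, one for each final node, so the final nodes are indexed by $J(K')$. Solving from the root downwards, we can prescribe every component of the map except those at the final nodes. The only remaining freedom is the value of $b$ at the root, which changes all the final components by the same amount. Thus the cokernel is $W(K')$. It is represented by perturbations of the equations at the final nodes, and on the chart of $K'$ these are $\chi^{u+1}$ times the deformations \eqref{eq:first_order}.
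\end{proof}

\begin{thm}\label{thm:unobstructed}
For every Minkowski complex,
\[
\Ext^2(\LL_\cX,\cO_\cX) = 0 \qquad\text{and}\qquad \Ext^1(\LL_\cX,\cO_\cX) = \bigoplus_{m \in \partial P^\circ \cap M} W_{\tau(m)}.
\]
The summand indexed by $m$ has degree $m$, and restricts to $U_\sigma$ by the pull-back $W_{\tau(m)} \to W_{\tau(m) \cap \sigma}$, where $W_\varnothing := 0$.
\end{thm}
\begin{proof}
We first show that the natural map from $\cT^0$ to the tangent sheaf of $X_P$ is an isomorphism. Recall that the derivations of degree $u$ of an affine toric variety form the Lie algebra of the torus if $u$ is non-negative on all rays. They form the line spanned by a ray generator if $u$ is $-1$ on that generator and non-negative on all the others, and they vanish otherwise. Fix a facet $\sigma$ and $m \in M$. If $m \geq 0$ on $\sigma$, both sheaves have the space $L_\CC/\mathfrak{g} = N_\CC$ in degree $m$. Since each $K_v$ is a point, $\pi^\star m$ is of the second kind on $K_\sigma$ if and only if $m$ is so on $\sigma$, and the two lines correspond. Hence $\cT^0 = \Omega^{[n-1]}_{X_P} \otimes \cO(-K_{X_P})$. This sheaf has no higher cohomology, by Bott--Steenbrink--Danilov vanishing \cite[Theorem~9.3.1]{CLS}, \cite{Fujino}.

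By Lemma~\ref{lem:T1}, $\cT^1(U_\sigma)_m$ is zero unless $\min_\sigma m = -1$. In that case it is $W_\tau$, where $\tau$ is the face of $\sigma$ on which the minimum is attained. Under restriction to a smaller chart, or multiplication by a monomial, $\tau$ can only shrink or disappear, and the induced map is the pull-back. Hence $\dim \tau$ defines a filtration of $\cT^1$ by coherent subsheaves. The associated graded sheaf is $\bigoplus_\tau W_\tau \otimes \mathcal{G}_\tau$, where $\mathcal{G}_\tau(U_\sigma)$ is zero unless $\tau \subset \sigma$, and otherwise has a basis consisting of the $\chi^m$ for which $m = -1$ on $\tau$ and $m > -1$ on $\sigma \setminus \tau$. That is,
\[
\mathcal{G}_\tau \cong \omega_{V_\tau} \otimes \cO(-K_{X_P}).
\]
As $-K_{X_P}$ is ample, $\mathcal{G}_\tau$ has no higher cohomology. Its sections have a basis indexed by the $m$ such that $\tau(m) = \tau$. The theorem follows from the local-to-global spectral sequence.
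\end{proof}

\begin{rem}
If the facets of $P$ are themselves PJ polytopes we may take $K = \partial P$. Then $\cX = X_P$, and so $X_P$ is unobstructed.
\end{rem}

\begin{cons}\label{cons:family}
Let $(R,\fm)$ be the completed local ring of the vector space $\Ext^1(\LL_\cX,\cO_\cX)$ at the origin. Obstructions to deforming $\cX$ lie in $\Ext^2(\LL_\cX,\cO_\cX)$ \cite{Aoki}, so the universal first order deformation extends to compatible flat deformations $\cX_k$ over $R/\fm^{k+1}$. As $T$ is linearly reductive, we may make every choice $T$-equivariantly; compare \cite{Rim}.

Let $\sigma$ be a facet. The torsor $Y_\sigma \to \cU_\sigma$ lifts to each order, since $\cU_\sigma$ has no higher quasi-coherent cohomology. Thus the chart of $\cX_k$ is $[\Spec B_k/G_\sigma]$, where $B_k$ is obtained by perturbing the equations \eqref{eq:tree}. The perturbations may be taken homogeneous for the $L^\star$-grading, where the co-ordinates on $W_{\tau(m)}$ have degree $-\pi^\star m$.

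The rings $B_k^{G_\sigma}$ are flat over $R/\fm^{k+1}$, and glue to deformations $X_k$ of $X_P$. The anti-canonical bundle lifts, so by Grothendieck's existence theorem the $X_k$ come from a flat projective family
\[
\fX \to \Spec R
\]
of Gorenstein Fano varieties. We write $X_\eta$ for its generic fibre, and $H_0$ for the closure of the image of $\Spec R$ in the Hilbert scheme.
\end{cons}

The scheme $\fX$ is excellent, and its closed points lie in $X_P$. Regularity, the codimension of the singular locus, and discrepancies can therefore be read from the completed local rings at closed points of $X_P$. They pass to $X_\eta$ by localisation, and to the general member of $H_0$ by spreading out.

\section{Constructions of Fano varieties}\label{sec:singularities}

We determine the singularities of $\fX$ for a class of complexes which is somewhat larger than that in Example~\ref{eg:datum}.

\begin{dfn}
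A Minkowski complex is \emph{split} if, for each facet $\sigma$ and each $\times$-node $\nu$ of $K_\sigma$, there is an $m_\nu \in P^\circ \cap M$ such that $\pi^\star m_\nu = -h_\nu$ on $K_\sigma$, and such that the children of $\nu$ come from distinct factors of $K_{\tau(m_\nu)}$.
\end{dfn}

Here we use that the children of $\nu$ are factors of the face $\{h_\nu = 1\} = K_{\tau(m_\nu) \cap \sigma}$. The complex of a Minkowski datum is split: the only possible $\times$-node is the root, and we take $m_\nu = m_\sigma$.

Fix a facet $\sigma$ and a $*$-node $j$ of $K_\sigma$, and let $\ell,\ell'$ be leaves which are children of $j$. Replacing $\ell$ by $\ell'$ in a vertex of $K_\sigma$ moves its image in $N$ by a vector $a_{\ell'} - a_\ell$ which does not depend on the vertex. This defines points $a_\ell \in N$, up to one translation for each $j$. Let $F_j$ be the convex hull of those belonging to $j$. The \emph{Cayley cone} $C_\sigma$ is the cone spanned by the vectors
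\[
(a_\ell,e_j) \in N \oplus \bigoplus_j \ZZ e_j, \qquad \ell \text{ a leaf with parent } j.
\]
Let $Z_\sigma$ be its affine toric variety, formed in the saturated sublattice which it spans. For a Minkowski datum $F_j = F_{\sigma,j}$.

\begin{pro}\label{pro:local}
If $K$ is split, then the completed local ring of $\fX$ at any closed point of $U_\sigma$ is a power series ring over a completed local ring of $Z_\sigma$. In particular, if all the $F_j$ are empty then $X_\eta$ is terminal. If all faces of the cones $C_\sigma$ of dimension at most $c$ are unimodular, then $X_\eta$ is smooth in codimension $c$.
\end{pro}
\begin{proof}
We use the equations at the $*$-nodes to eliminate the corresponding variables. The chart of $\cX_k$ is then defined, in the variables attached to leaves and $\times$-nodes, by
\begin{equation}\label{eq:perturbed}
\prod_{\mu \text{ child of } j} w_\mu = w_\nu + c_j \qquad (j \text{ a child of a $\times$-node } \nu),
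\end{equation}
where $c_j \equiv 0 \bmod \fm$. Since $K$ is split, the $w_\nu$ and these equations are $G_\sigma$-invariant.

The quotient of $L^\star$ by $1$ and by the $h_\nu$ for $\times$-nodes $\nu$ is generated by the $h_\ell$ for leaves $\ell$, with one relation $\sum h_\ell = 0$ for each parent $j$. Hence a monomial $\prod w_\ell^{k_\ell}$ in the leaves is invariant if and only if $k_\ell = \langle m,a_\ell \rangle + b_j$ for some $m \in M$ and integers $b_j$. So $X_k$ is cut out by \eqref{eq:perturbed} in the product of $Z_\sigma$, the affine space with co-ordinates $w_\nu$, and $\Spec R/\fm^{k+1}$.

Let $\nu$ be a $\times$-node with $s$ children. The map from $W_{\tau(m_\nu)}$ to $\CC^s/\{\text{constants}\}$ is surjective, so we may choose $s-1$ parameters of degree $m_\nu$ whose directions map to a basis. We solve the $s$ equations at $\nu$ for these parameters and $w_\nu$, simultaneously for all $\nu$. By the proof of Lemma~\ref{lem:T1}, to first order these $s$ unknowns occur only in the equations at $\nu$ and at its ancestors. As $\chi^{m_\nu}w_\nu = 1$, they enter the equations at $\nu$ through an invertible constant matrix. The Jacobian modulo $\fm$ is thus block triangular and invertible. The first claim follows from the formal implicit function theorem.

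The cone $C_\sigma$ is the cone over a polytope at height one, whose lattice points are the lattice points of the $F_j \times \{e_j\}$. A Gorenstein toric variety is terminal exactly when this polytope is empty. The remaining claims follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smoothing}]
A face of $C_\sigma$ is obtained by choosing a face $\tau$ of $\sigma$, and taking the Cayley cone of the corresponding faces of some of the $F_{\sigma,j}$. Those faces which are points split off as factors $\RR_{\geq 0}$. What remains is the Cayley cone of a subset $J \subset J(\tau)$. It has dimension $|J| + \dim \sum_J F_{\tau,j}$, and it is unimodular exactly when $J$ is. By Proposition~\ref{pro:local}, $X_\eta$ is terminal and its singular locus has codimension at least $\delta$.

Suppose that $\delta \leq n$, and that it is attained by $J \subset J(\tau)$. Minimising on $\tau$ a general linear function which is constant on $\sum_J F_{\tau,j}$, we may assume that $\dim \tau = \dim \sum_J F_{\tau,j}$. Then
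\[
a := \dim O_\tau = n - 1 - \dim \tau \geq |J| - 1.
\]
Near a point $o \in O_\tau$, the scheme $\fX$ is formally defined in $Z_\tau \times O_\tau \times \AA^1_z \times \Spec R$ by equations $z_j = z + c_j$, $j \in J(\tau)$, where $Z_\tau$ is the toric variety of the Cayley cone of $J(\tau)$. The maps $W_{\tau(m)} \to W_\tau$ are surjective whenever $\tau \subset \tau(m)$. So, as the tangent direction in $\Spec R$ varies, the first order terms of the differences $c_j - c_{j_0}$, for a fixed $j_0 \in J$, restrict on $O_\tau$ to arbitrary Laurent polynomials supported on the face of $P^\circ$ dual to $\tau$. This face has dimension $a$. We may therefore choose a direction $t^0$ for which the $|J|-1$ polynomials with $j \in J \setminus \{j_0\}$ vanish at $o$ with independent differentials.

The orbit closure in $Z_\tau$ indexed by $J$ lies in the singular locus, and is an affine space with co-ordinates $z_j$, $j \notin J$. Let $\Gamma$ be its preimage in the completion of $\fX$ at $o$; by the argument of Proposition~\ref{pro:local}, $\Gamma$ consists of singular points. After eliminating $z$ and the $z_j$, it is cut out of the completion of $O_\tau \times \Spec R$ by $|J|-1$ equations, which agree modulo $\fm^2$ with the first order terms above. Blow up $\fm$, and divide these equations by the exceptional co-ordinate. By the implicit function theorem the resulting scheme is formally smooth over the blow-up at $(o,t^0)$, of relative dimension $a - |J| + 1 = n - \delta$. Thus $\Gamma$ has a component of codimension $\delta$ which dominates $\Spec R$, and $X_\eta$ is singular in codimension $\delta$.
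\end{proof}

Smoothings of Calabi--Yau hypersurfaces in toric fourfolds are studied in \cite{BK,PrinceCY,Wuebben}. We obtain the following sufficient condition in all dimensions.

\begin{cor}
If $P$ has a Minkowski datum with $\delta \geq n$, then the anti-canonical hypersurfaces of $X_P$ are smoothable. For $n=4$ this holds whenever the edges of $P$ have length one and the summands are simplices.
\end{cor}
\begin{proof}
The bundle $\cO(-K_{X_P})$ is globally generated and has no higher cohomology, so its sections lift and $\cO(-K_X)$ is globally generated. If $\delta \geq n$ the singularities of $X$ are isolated, and Bertini's theorem applies. Empty triangles are unimodular, so if the summands are simplices then $\delta \leq 3$ forces two summands of a face to be parallel segments. That face then has an edge of length at least two.
\end{proof}

\begin{eg}
Let $f = z(x + y + x^{-1} + y^{-1}) + z^{-1}$. One facet of $P$ is the sum of two segments which span a sublattice of index two, and the others are standard triangles. Here $\delta = 4$, so $X$ is smooth. This is the familiar smoothing of the anti-canonical cone over $\PP^1 \times \PP^1$ to $\PP^3$, and indeed $[f^{4k}]_0 = (4k)!/(k!)^4$.
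\end{eg}

\begin{eg}
Let $P$ be the product of two reflexive hexagons, so that $X_P$ is a fourfold of degree $36$. A hexagon is the sum of three segments, and also of two triangles; a choice for each factor induces a Minkowski datum. If we use segments in both factors, then $\delta = 3+2 = 5$. We obtain a smooth Fano fourfold with mirror
\[
h(x_1,x_2)\,h(x_3,x_4) - 4, \qquad h(x,y) = (1+x)(1+y)(1+x^{-1}y^{-1}).
\]
If we use triangles in either factor, then $\delta = 2+2 = 4$. In this case $X$ has a non-empty finite singular locus, and its general anti-canonical divisor is smooth.
\end{eg}

\section{Quantum periods}\label{sec:periods}

We prove the following result, which contains Theorem~\ref{thm:mirror}.

\begin{thm}\label{thm:periods}
Let $K$ be a Minkowski complex for which $X_\eta$ is terminal, and let $X'$ be a smooth member of a family $H \supset H_0$. Then $\widehat{G}_{X'} = \pi_{f_K}$.
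\end{thm}

\subsection{Counting curves}
Gromov--Witten invariants are constant on the smooth members of $H$, so we may shrink $H$ around $[X_P]$. We may then assume that the universal family $\mathcal{Y} \to H$ has Gorenstein Fano fibres, and carries an anti-canonical section $\zeta$ which cuts out the toric boundary on $X_P$.

Fix $d \geq 2$, and let $\Conf$ be the space of $d$-tuples $(y_1,\ldots,y_d)$ of distinct points of $\AA^1$. Set $S := \{\zeta \neq 0\} \times \Conf \subset \mathcal{Y} \times \Conf$, and fix a point $s_0 \in S$ over the identity of $T \subset X_P$. Let $E \to S$ be the scheme whose fibre over $(x,y_1,\ldots,y_d)$ parametrises the maps $\varphi$, from $\PP^1$ to the fibre of $\mathcal{Y}$ containing $x$, such that
\begin{equation}\label{eq:conditions}
\varphi(\infty) = x, \qquad \operatorname{div}(\varphi^\star\zeta) = y_1 + \cdots + y_d.
\end{equation}

\begin{lem}\label{lem:count}
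After shrinking $S$ around $s_0$, the map $E \to S$ is finite. If $s \in S$ lies over a smooth member of $H$, the length of $E_s$ is $d!\,\langle \psi^{d-2}[\mathrm{pt}] \rangle_{0,1,d}$.
\end{lem}
\begin{proof}
Let $\cM \to S$ be the proper stack of one-pointed genus zero stable maps of degree $d$ which send the marked point to $x$. Call the component which carries the marked point the \emph{main component}, and let $c$ be the contraction onto it. The main component is a copy of $\PP^1$, with the marked point at $\infty$. The determinant of $Rc_\star$ of the complex $[\cO \to \varphi^\star\cO(-K)]$ defined by $\zeta$ is an effective divisor of degree $d$ on $\PP^1 \setminus \{\infty\}$, whose formation commutes with base change; see \cite{FP}. Its multiplicity at a point is the order of $\zeta$ on the main component, plus the degree of the tree attached there.

Translate this divisor so that its centre of mass is zero. Its elementary symmetric functions are then sections $e_k$ of $\psi^{\otimes k}$, for $2 \leq k \leq d$. They vanish simultaneously exactly when the divisor is supported at one point. This does not happen over $s_0$. Indeed, if the main component is contracted, then by stability it carries at least two trees, each of positive degree. If it is not contracted, it meets the toric boundary in at least two points, since every map $\AA^1 \to T$ is constant. After shrinking $S$ we thus have a morphism
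\[
\Phi \colon \cM \to \cP := \PP(2,3,\ldots,d)
\]
to a weighted projective stack, with $\Phi^\star\cO(1) = \psi$.

Let $E' \to S$ be the fibre of $\Phi$ over the point of $\cP$ given by $\sum y_i$. It is proper over $S$. Over $s_0$, a tree attached to the main component of a map in $E'$ would have degree one, and would be attached at a point mapping to $T$. This is impossible, as a rational curve which meets $T$ meets the boundary twice, and the boundary is Cartier. After shrinking $S$ we therefore have $E' = E$. The maps in $E_{s_0}$ have the form $y \mapsto \prod_i (y-y_i)^{n_i}$ with $n_i \in \partial P \cap N$. There are finitely many of these, so $E$ is finite near $s_0$.

If $s$ lies over a smooth member, then $\cM_s$ has virtual dimension $d-2$. The scheme $E_s$ has the expected dimension zero, so its virtual class is its fundamental class. Hence $\Phi_\star[\cM_s]^{\mathrm{vir}} = \operatorname{length}(E_s)\,[\cP]$. As $\int_\cP c_1(\cO(1))^{d-2} = 1/d!$, the lemma follows.
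\end{proof}

Let $R'$ be the completed local ring of $\fX \times \Conf$ at $s_0$, and let $\xi \to S$ be a geometric generic point of $\Spec R'$.

\begin{lem}\label{lem:generic}
Every map $\varphi \in E_\xi$ has image in the smooth locus, and $E \to S$ is \'etale at $\varphi$.
\end{lem}
\begin{proof}
Let $X$ be the geometric generic fibre of $\fX$. Choose a resolution $\widetilde{X} \to X$ which is an isomorphism over the smooth locus, and whose exceptional locus is a divisor. The conditions \eqref{eq:conditions} at $\xi$ define the generic point of $X \times \Sym^d\AA^1$. So the lift $\widetilde{\varphi}$ passes through the generic point of $\widetilde{X}$, and is free \cite[II.3.10]{Kollar}. Its component of $\Hom(\PP^1,\widetilde{X})$ has dimension $n - \deg \widetilde{\varphi}^\star K_{\widetilde{X}}$, and dominates $X \times \Sym^d\AA^1$. Hence $-\deg \widetilde{\varphi}^\star K_{\widetilde{X}} \geq d$. As $X$ is terminal, this forces $\widetilde{\varphi}$ to avoid the exceptional divisors.

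The map from this component to $X \times \Sym^d\AA^1$ is therefore generically finite, and so it is \'etale at $\varphi$. Since $\varphi$ is free, the relative Hom scheme is smooth over $H$ at $\varphi$, and the second claim follows from the fibrewise criterion.
\end{proof}

It follows that $E \to S$ is finite \'etale over a neighbourhood of the image of $\xi$. This neighbourhood contains points over smooth members of $H$. By Lemma~\ref{lem:count}, it remains to prove that $E_\xi$ has $[f_K^d]_0$ points.

\subsection{Lifting curves to the stack}
Choose a local injection $R' \to \Lambda = \kappa[[t]]$, with $\kappa$ algebraically closed, such that all points of $E_\xi$ are defined over the fraction field of $\Lambda$. As $E$ is finite, these points are the elements of $E(\Lambda)$. From now on $\fX$, $X_k$, $\cX_k$ and $B_k$ denote the base changes to $\Lambda$ and $\Lambda/t^{k+1}$. A \emph{formal curve} is a compatible system of maps $\PP^1_{\Lambda/t^{k+1}} \to \cX_k$ whose compositions with $\cX_k \to X_k$ satisfy \eqref{eq:conditions}. By Grothendieck's existence theorem a formal curve defines an element of $E(\Lambda)$.

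\begin{lem}\label{lem:formal_curves}
There are exactly $[f_K^d]_0$ formal curves.
\end{lem}
\begin{proof}
First take $k=0$. Near $y_i$ a curve $\varphi$ lifts to an arc in some $Y_\sigma$, whose generic point lies in $T_\sigma$ and on which $z$ has order one. The valuation of this arc is a lattice point of $K_\sigma$, and hence a vertex $q_i$. Thus $\varphi$ maps to the smooth, non-separated toric scheme $U := \bigcup_q U_q$, and $\varphi(y) = \prod_i (y-y_i)^{\pi(q_i)}$. The condition at $\infty$ is that $\sum_i \pi(q_i) = 0$. Conversely each such tuple $(q_1,\ldots,q_d)$ defines a curve, and there are $[f_K^d]_0$ tuples.

Comparing the tangent bundle of $U$ with the trivial logarithmic tangent bundle gives
\[
0 \to N \otimes \cO_{\PP^1}(-\infty) \to \varphi^\star T_U(-\infty) \to \bigoplus_i \kappa_{y_i} \to 0.
\]
Hence $H^1(\varphi^\star T_U(-\infty)) = 0$, and $H^0(\varphi^\star T_U(-\infty))$ maps isomorphically to $\bigoplus_i \kappa_{y_i}$. This map is the derivative of $\zeta$ at the points $\varphi(y_i)$. So $\varphi$ lifts uniquely to each order subject to \eqref{eq:conditions}.
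\end{proof}

We must show that each element of $E(\Lambda)$ comes from exactly one formal curve. Fix a facet $\sigma$ and write $G = G_\sigma$. Decomposing $B_k$ under the characters $\lambda$ of $G$, set
\[
\widehat{B} := \bigoplus_\lambda \varprojlim_k B_{k,\lambda}, \qquad \widehat{A} := \widehat{B}^G.
\]
The ring $\widehat{A}$ is the $t$-adic completion of the co-ordinate ring of an affine open subset of $\fX$ with special fibre $U_\sigma$. The ring $\widehat{B}$ is finitely generated over $\widehat{A}$ and flat over $\Lambda$, with special fibre $Y_\sigma$. Let $A_{\mathrm{sm}} \subset \Spec \widehat{A}[1/t]$ be the preimage of the smooth locus of the generic fibre of $\fX$.

\begin{lem}\label{lem:torsor}
The map $\Spec \widehat{B} \to \Spec \widehat{A}$ is a $G$-torsor over $A_{\mathrm{sm}}$.
\end{lem}
\begin{proof}
Every non-empty closed $G$-invariant subset of $\Spec \widehat{B}$ has closed image in $\Spec \widehat{A}$, and so meets $Y_\sigma$. As $Y_\sigma$ is normal and Cohen--Macaulay, so is $\widehat{B}$. Let $\Sigma \subset \Spec \widehat{A}$ be the closed set over which the map is not a torsor. It is disjoint from $X^\circ$, and hence has codimension at least two.

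We claim that the preimage of $\Sigma \cap A_{\mathrm{sm}}$ also has codimension at least two. Granting this, the weight spaces of $\widehat{B}$ are reflexive of rank one on the regular scheme $A_{\mathrm{sm}}$, and so are invertible. The multiplication maps between them are isomorphisms outside $\Sigma$, and hence everywhere on $A_{\mathrm{sm}}$. This proves the lemma.

Suppose that the preimage has a divisorial component, with closure $D$. The finitely many translates of $D$ form an invariant set, so $D$ meets $Y_\sigma$. The intersection has codimension one in $Y_\sigma$ and misses $T_\sigma$. It therefore contains the boundary divisor of some vertex $q$. Let $C$ be the completed local ring of $\widehat{B}$ at the generic point of this boundary divisor. Near this point $\Spec B_k$ is a $G$-torsor over the trivial deformation of $U_q$. So $C$ is regular, and the co-ordinate vector fields of $U_q$ lift to $\Lambda$-derivations $\partial_1,\ldots,\partial_n$ of $C$.

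Let $\Omega$ generate the relative dualising sheaf of $\fX$ over $\widehat{A}$. For $g = (g_1,\ldots,g_n) \in \widehat{A}^n$, write $dg_1 \wedge \cdots \wedge dg_n = \operatorname{Jac}(g)\,\Omega$ with $\operatorname{Jac}(g) \in \widehat{A}$. Then
\begin{equation}\label{eq:crepant}
\det(\partial_i g_j) = (\text{unit of } C) \cdot \operatorname{Jac}(g).
\end{equation}
To see this, note that the dualising sheaf of $\cU_\sigma$ is generated by $z$ times the invariant volume form of $T$. Lift this to a compatible system of generators $\Omega'$ on the $\cX_k$. Over $X^\circ$ we have $\cX_k = X_k$, so $\Omega/\Omega'$ is a unit there. It extends to a unit on $U_\sigma$, since $X_k$ is Cohen--Macaulay. As $\Omega'$ generates the canonical bundle of the deformation of $U_q$, so does $\Omega$. This is \eqref{eq:crepant}.

The image of $D$ meets $A_{\mathrm{sm}}$ and has codimension at least two. Take local co-ordinates at a general closed point of this image. This gives $g$ such that $g_1$ and $g_2$ vanish on $D$, while $\operatorname{Jac}(g)$ does not. Let $\varpi \in C$ define a branch of $D$. Since $\varpi$ divides $g_1$ and $g_2$, the first two columns of $(\partial_i g_j)$ are multiples of $(\partial_i\varpi)$ modulo $\varpi$. So $\varpi$ divides the determinant, contradicting \eqref{eq:crepant}.
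\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periods}]
Let $\varphi \in E(\Lambda)$. Away from the points $y_i$, its reduction modulo $t^{k+1}$ maps to the open set $T$, where $\cX_k = X_k$. So it lifts uniquely there.

The completion of $\varphi$ at $y_i$ is a map $\Spec \Lambda[[y]] \to \Spec \widehat{A}$, for some facet $\sigma$. The prime $(t)$ maps to $T$. By Lemma~\ref{lem:generic}, every other point of the punctured spectrum maps to $A_{\mathrm{sm}}$. By Lemma~\ref{lem:torsor}, the punctured spectrum lifts uniquely to $[\Spec \widehat{B}/G]$. This lift consists of a $G$-torsor and an equivariant map to an affine scheme. Both extend uniquely over the closed point, as $\Lambda[[y]]$ is regular of dimension two and $G$ is diagonalisable.

As in Lemma~\ref{lem:formal_curves}, the extension maps to one of the charts $U_q$. The lift away from $y_i$ extends across $y_i$ as a map to this chart, since the regularity of its co-ordinates can be checked after completion. Thus $\varphi$ comes from a unique formal curve. By Lemma~\ref{lem:formal_curves}, $E_\xi$ has $[f_K^d]_0$ points, as required.
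\end{proof}

\section{Fano threefolds}\label{sec:threefolds}

Let $n=3$. An \emph{$A$-triangle} is a polygon equivalent to $T_k := \operatorname{conv}((0,0),(k,0),(0,1))$ for some $k \geq 1$. Suppose that each facet of $P$ is written as a Minkowski sum of unit segments and $A$-triangles. Attach $1+x$ to a segment, and $(1+x)^k + y$ to $T_k$. The \emph{Minkowski polynomial} $f$ is the Laurent polynomial without constant term whose restriction to each facet is, up to a monomial, the product of the polynomials of its summands.

Let $\tau$ be an edge of length $\ell$. For each of the two facets containing $\tau$, the summands which contribute to $\tau$ partition a set of $\ell$ unit segments. Following \cite{CHP}, we say that $f$ satisfies the \emph{matching condition} if, whenever the edge of $P^\circ$ dual to $\tau$ has length one, the two sets can be identified so that no two segments lie in the same part of both partitions. Some condition of this kind is needed for $X_P$ to be smoothable \cite{Petracci}.

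\begin{cons}
The triangle $T_k$ is the image of the PJ polytope $\{\mathrm{pt}\} * [0,1]^k$, where the cube maps to the base by the sum of its co-ordinates. For a facet $\sigma$, let $K_\sigma$ be the product of these polytopes and of the segments. The face of $K_\sigma$ over an edge of length $\ell$ is a cube $[0,1]^\ell$. We glue the two cubes over an edge by a bijection of their factors, chosen as in the matching condition when the dual edge has length one. This is a Minkowski complex, with $f_K = f$.
\end{cons}

This complex need not be split, so Proposition~\ref{pro:local} does not apply.

\begin{pro}\label{pro:threefolds}
If $f$ satisfies the matching condition, then $X_\eta$ is terminal.
\end{pro}
\begin{proof}
We first show that the singularities are isolated. Let $\tau$ be an edge of length $\ell \geq 2$, and let $o \in O_\tau$. The Cayley cone of $\ell$ parallel unit segments gives the hypersurface $\alpha\beta = z_1 \cdots z_\ell$. Hence the completion of $\fX$ at $o$ is a hypersurface
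\[
\alpha\beta = \prod_{e=1}^\ell (z + c_e), \qquad c_e \equiv 0 \bmod \fm.
\]
The linear terms of the $c_e$ at $o$ are pairwise distinct linear forms in the parameters. Indeed, by Theorem~\ref{thm:unobstructed} it is enough to find, for any two factors of $K_\tau$, a lattice point $m$ of the dual edge such that they come from distinct factors of $K_{\tau(m)}$. If the dual edge has an interior lattice point we take that point. Otherwise one of its endpoints will do, by the matching condition.

By the splitting lemma the equation becomes $\alpha\beta = g$, where $g$ does not involve $\alpha,\beta$ and its initial form is a product of distinct linear forms. So $g$ is reduced, and $\fX$ is regular in codimension two near $o$. If $X_\eta$ had a singular curve, its closure would be a codimension two subset of the singular locus of $\fX$. The special fibre of this closure would be a positive-dimensional subset of the singular locus of $X_P$, and so would meet some $O_\tau$ as above. This is a contradiction.

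Say that a local ring has \emph{type $A$} if it is regular, or is a hypersurface whose equation has a quadratic part of rank at least two. This property lifts from a quotient by a regular sequence, and by the splitting lemma it is preserved by localisation. We show that $\fX$ has type $A$ at every point of codimension three.

The closure of such a point contains a closed point $x \in U_\sigma$, for some facet $\sigma = \sum_j F_j$. Let $\widehat{\cO}$ be the completed local ring of $\fX$ at $x$, and let $\mathfrak{p} \subset \widehat{\cO}$ be a prime of height three over the given point. Set to zero all the parameters except those in $W_\sigma$. By homogeneity, a monomial of degree $a \geq 1$ in the remaining parameters can perturb the equation at a node $\nu$ only if $h_\nu - a \geq 0$; that is, only if $a=1$ and $h_\nu=1$. The restricted family is therefore exactly $\{z_j = z + t_j\}$, as in \eqref{eq:first_order}. Its total space is the quotient of $\prod_j Y_{K_j}$ by $G_\sigma$, which is the toric variety $Z$ of the Cayley cone of the $F_j$.

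Thus a completed local ring of $Z$ is the quotient of $\widehat{\cO}$ by a regular sequence. By Krull's theorem, $\mathfrak{p}$ specialises to a point of codimension at most three in this quotient. The singular faces of the Cayley cone of dimension at most three come from a segment, a segment and a point, a triangle $T_k$, or two parallel segments. In each case the singularity has the form $\alpha\beta = z_1^{k_1}z_2^{k_2}$, which has type $A$. Hence so does $\widehat{\cO}_{\mathfrak{p}}$.

The singularities of $X_\eta$ are therefore isolated compound Du Val points, and these are terminal \cite{Reid}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threefolds}]
By Proposition~\ref{pro:threefolds}, the general member of $H_0$ is a Fano threefold with Gorenstein terminal singularities. Every such threefold is smoothable \cite[Theorem~11]{Namikawa}. Hence $H_0$ lies in a component of the Hilbert scheme which has a smooth member $X'$. By Theorem~\ref{thm:periods}, $\widehat{G}_{X'} = \pi_f$.
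\end{proof}

\end{document}
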